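\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{openproblem}{Open Problem}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Lay}{Lay}
\DeclareMathOperator{\cl}{cl}

\title{Graph Colouring Stays Hard for Polynomial Calculus\\ on Dense Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the degree that polynomial calculus needs to prove that a graph is not $k$-colourable. For the random graph with $n$ vertices and average degree $d$, we show that this degree is $n/d^{1+\Theta(1/k)}$ over every field, for fixed $k\ge3$ and $d$ ranging from a large constant to a power of $n$. For three colours the lower bound is $\Omega(n/(d^4\log d))$, and for $k=\Theta(\log d)$ we determine the degree up to a constant factor. The previous bound $n/d^{O(d)}$ of [Conneryd et al.~'23], which followed the worst-case result of [Lauria and Nordstr\"om~'17], is trivial once $d\ge\log n$. As a consequence, for every $\eps>0$ there are a constant $k$ and graphs of chromatic number $n^{1-\eps}$ for which refuting $k$-colourability takes degree $n^{\Omega(\eps)}$. The lower bounds hold for any graph whose small subgraphs are sparse, in both standard encodings. We obtain them by replacing monomial orders with a vanishing theorem for the homology of complexes of partial colourings.
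\end{abstract}

\section{Introduction}

How far from being $k$-colourable can a graph be without an algebraic algorithm noticing? Algorithms based on Hilbert's Nullstellensatz or on Gr\"obner bases write the colouring constraints as polynomial equations and look for a contradiction among their low-degree consequences. Their running time is governed by the degree at which a contradiction first appears. This degree is known to be linear for some graphs whose chromatic number is a constant. Our aim is to understand how it decreases as the graph becomes denser and the chromatic number grows.

\subsection{Brief Background}

The algebraic approach to colouring goes back to Bayer~\cite{Bayer} and was turned into practical algorithms by De~Loera et al.~\cite{DLMM}. Such algorithms are captured by the proof system \emph{polynomial calculus}~\cite{CEI}. Lauria and Nordstr\"om~\cite{LN} constructed, for each $k\ge3$, non-$k$-colourable graphs with $O(k^4n)$ vertices of degree $O(k^2)$ that require polynomial calculus degree $\Omega(n)$. Their proof is a reduction from the pigeonhole principle, and a general theory of such reductions is given in~\cite{AO}.

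Lauria and Nordstr\"om asked whether random graphs are also hard. Building on an idea of Romero and Tun\c{c}el~\cite{RT}, Conneryd, de~Rezende, Nordstr\"om, Pang and Risse~\cite{CRNPR} proved that they are. For random graphs of average degree $d$ their degree lower bound is $n/d^{O(d)}$, and the same bound was later transferred to hierarchies for approximate colouring~\cite{CGP}. It is linear when $d$ is a constant, but it gives no information beyond $d=O(\log n/\log\log n)$.

More is known for the weaker resolution proof system. Beame, Culberson, Mitchell and Moore~\cite{BCMM} proved lower bounds on resolution size whose exponents decay only polynomially with $d$, as well as upper bounds of the same form.

\subsection{Our Contributions}

We establish such a polynomial trade-off for polynomial calculus. Put $\rho_3=4/3$, and for $k\ge4$ put
\[
\rho_k=\begin{cases}\frac12\bigl(\lfloor k/2\rfloor+1\bigr)&\text{in positive characteristic,}\\[2pt]
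\frac12\lceil 2k/3\rceil&\text{in characteristic zero.}\end{cases}
\]
Let $\gamma_k=\rho_k/(\rho_k-1)$. A graph is \emph{$(s,\alpha)$-sparse} if every set $S$ of at most $s$ vertices spans at most $\alpha|S|$ edges. All our degree lower bounds hold both for the Boolean encoding and for the roots-of-unity encoding.

\begin{theorem}\label{th:sparse}
Let $k\ge3$ and $0<\eps<1$. If $G$ is $(s,(1-\eps)\rho_k)$-sparse, then every polynomial calculus refutation of the $k$-colourability of $G$ has degree greater than $\eps s/2$.
\end{theorem}

The theorem makes no assumption about the maximum degree, girth or chromatic number of $G$, and the density it allows grows linearly with $k$. For random graphs it gives our main result.

\begin{theorem}\label{th:random}
There is an absolute constant $c>0$ with the following property. Let $k$ and $d$ be functions of $n$ with $3\le k\le d\le n$, and suppose that
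\[
\beta=\frac{n\,(k/d)^{\gamma_k}}{1+\frac1k\ln(d/k)}
\]
tends to infinity. Then asymptotically almost surely (a.a.s.) polynomial calculus requires degree at least $c\beta$ to refute that $G\sim\cG(n,d/n)$ is $k$-colourable.
\end{theorem}

The following upper bounds, for the Boolean encoding, show how close this is to the truth.

\begin{proposition}\label{pr:upper}
Let $G\sim\cG(n,d/n)$ and $k\ge3$. A.a.s.\ the $k$-colourability of $G$ has a refutation of degree
\begin{enumerate}
\item[(a)] $k+1$, if $k$ is fixed and $d/n^{1-2/k}\to\infty$;
\item[(b)] $O(nk\log k/d)$, if $d\ge8k\ln k$ and $nk/d\to\infty$;
\item[(c)] $O_k\bigl(\lceil n/d^{1+1/(k-2)}\rceil\bigr)$, if $k$ is fixed and $d_0(k)\le d=o(n)$;
\item[(d)] $O_K(nk/d)$, if $k\le K\ln d$ for a constant $K\ge1$ and $d\ge d_0(K)$.
\end{enumerate}
\end{proposition}

By (c), the exponent of $d$ is $1+\Theta(1/k)$. By (a), no exponent smaller than $k/(k-2)$ can be valid for all $d$. We do not reach that value. The table shows the remaining gap.
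\[
\begin{array}{l|ccccccc}
k&3&4&5&6&7&8&k\ge4\\\hline
\gamma_k\text{ in positive characteristic}&4&3&3&2&2&5/3&\le1+4/(k-3)\\
\gamma_k\text{ in characteristic zero}&4&3&2&2&5/3&3/2&\le1+3/(k-3)\\
\text{limit imposed by (a)}&3&2&5/3&3/2&7/5&4/3&\phantom{\le{}}1+2/(k-2)
\end{array}
\]
The gap in the exponent stops mattering once $k$ is logarithmic in $d$.

\begin{corollary}\label{cor:tight}
If $k\ge\max\{3,\ln d\}$ and $d\ge8k\ln k$, then a.a.s.\ the least degree of a refutation of the $k$-colourability of $\cG(n,d/n)$ in the Boolean encoding is $\Omega(nk/d)$ and $O(nk\log k/d)$. If moreover $k=O(\log d)$, then it is $\Theta(nk/d)$.
\end{corollary}

It also follows that low-degree reasoning can miss almost all of the chromatic number.

\begin{corollary}\label{cor:gap}
Let $0<\eps<1/4$ and let $n$ be large. Over every field there are $n$-vertex graphs
\begin{enumerate}
\item[(a)] of chromatic number at least $n^{1/4-\eps}$ for which refuting $3$-colourability requires degree $n^{\eps}$;
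\item[(b)] of chromatic number at least $n^{1-\eps}$ for which refuting $(\lceil16/\eps\rceil+3)$-colourability requires degree $n^{\eps/4}$.
\end{enumerate}
\end{corollary}

\subsection{Techniques}

The usual way of proving degree lower bounds is to fix an order on monomials and reduce each monomial modulo a small satisfiable subsystem~\cite{Razborov,AR}. In~\cite{RT,CRNPR} the subsystem has to be closed under paths that descend in a vertex order. This is the source of the factor $d^{O(d)}$.

We use no monomial order. We measure a vertex set $S$ by $\delta(S)=\rho|S|-e(S)$, where $e(S)$ counts the edges inside $S$. This function and the closure it defines come from Hrushovski's work in model theory~\cite{Hrushovski}. For each threshold, we glue together the spaces of functions on legal colourings of the sets whose measure is below the threshold. A degree lower bound follows if raising the threshold never identifies a nonzero element with zero. This is a question about the first homology of a chain complex.

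For $k\ge4$, a decision tree cuts the complex into complexes of partial list colourings of bounded-degree graphs. Over an arbitrary field we treat these by adapting the argument of Bj\"orner, Lov\'asz, Vre\'cica and \v{Z}ivaljevi\'c~\cite{BLVZ} for chessboard complexes, which correspond to cliques. In characteristic zero we use angles between subspaces, a form of Garland's method~\cite{Garland} developed in~\cite{DJ,GO}. Chessboard homology was recently used in proof complexity by Braun~\cite{Braun} for the pigeonhole principle, and the connectivity of partial list colouring complexes is studied for a different purpose in~\cite{BB}.

For $k=3$ this argument loses too much. There we borrow from~\cite{RT,CRNPR} the idea of colouring the outside of a closed set so that each neighbour of the set keeps two available colours, and combine it with an induction on homology.

\subsection{Outline of This Paper}

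Section~\ref{sec:prelim} contains the definitions. The lower bounds are proved in Section~\ref{sec:lower} and the upper bounds in Section~\ref{sec:upper}. Section~\ref{sec:concl} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and $[k]=\{1,\dots,k\}$. We write $S+v$ and $S-v$ for adding and removing an element. The number of neighbours of $v$ in $S$ is $\deg_S(v)$, and $e(S,T)$ is the number of edges between disjoint sets $S$ and $T$. If the vertices are ordered, then $\deg^-(v)$ and $\deg^+(v)$ count the earlier and the later neighbours of $v$.

\subsection{Proof Complexity}

Fix a field $\F$ and a set of polynomials over $\F$, called axioms. A \emph{polynomial calculus refutation} is a sequence of polynomials ending in $1$, each of which is an axiom, a linear combination of two earlier polynomials, or an earlier polynomial multiplied by a variable. Its \emph{degree} is the largest degree of a polynomial in it, and its \emph{size} is the total number of monomials. Degree lower bounds for polynomial calculus also apply to Nullstellensatz certificates.

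If constant-degree axioms over $N$ Boolean variables require degree $D$, then they require size $\exp(\Omega((D-O(1))^2/N))$~\cite{IPS}. Thus for fixed $k$, Theorem~\ref{th:random} gives the size lower bound $\exp(\Omega(n/(d^{2\gamma_k}\log^2d)))$ in the Boolean encoding.

\subsection{The Graph Colouring Problem}

The \emph{Boolean encoding} of the $k$-colourability of $G$ has the axioms
\[
\sum_{c\in[k]}x_{v,c}-1,\qquad x_{v,c}^2-x_{v,c},\qquad x_{v,c}x_{v,c'}\quad(c\ne c'),\qquad x_{u,c}x_{v,c}\quad(uv\in E(G)).
\]
The \emph{roots-of-unity encoding}, defined when the characteristic does not divide $k$, has the axioms
\[
y_v^k-1,\qquad \sum_{j=0}^{k-1}y_u^jy_v^{k-1-j}\quad(uv\in E(G)).
\]
For lower bounds we may extend $\F$ so that it contains a primitive $k$th root of unity $\omega$, and read $y_v$ as $\omega^c$ when $v$ has colour $c$. The lower bounds use only two features of these encodings:
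\begin{enumerate}
\item[(E1)] Each variable is a function of the colour of one vertex.
\item[(E2)] If an axiom $P$ mentions the vertex set $S$, then $|S|\le\deg P$ and $P$ vanishes on all legal colourings of $G[S]$.
\end{enumerate}

We will also need lists $L(v)\subseteq[k]$ of allowed colours. A colouring of a vertex set $B$ is \emph{legal} if it respects the lists and no edge inside $B$ is monochromatic. Let $\Fun(B)$ be the space of $\F$-valued functions on the legal colourings of $B$, so that $\Fun(\emptyset)=\F$. If $B\subseteq B'$, then $f\in\Fun(B)$ defines an element of $\Fun(B')$, which we also call $f$. This map need not be injective.

\section{Degree Lower Bounds for Polynomial Calculus}\label{sec:lower}

The proof has three parts.
\begin{enumerate}
\item We attach a chain complex to a family of vertex sets, and show that degree lower bounds follow if certain families, called layers, have no homology in positive degrees.
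\item We prove that this is so, first for $k\ge4$ and then for $k=3$.
\item We estimate the sparsity of random graphs.
\end{enumerate}

\subsection{The Colouring Complex}

Let $G$ be a graph on an ordered vertex set $V$, with lists $L$. A family $\cS\subseteq2^V$ is \emph{convex} if it contains every set lying between two of its members. For such a family let
\[
C_i(G,L;\cS)=\bigoplus_{\substack{B\cap E=\emptyset,\ |E|=i\\ B\cup E\in\cS}}\Fun(B),
\]
and write $[f;B,E]$ for the element $f$ in the summand $(B,E)$. For $E=\{v_1<\dots<v_i\}$ define
\[
\partial[f;B,E]=\sum_{j=1}^i(-1)^j\bigl([f;B+v_j,E-v_j]-[f;B,E-v_j]\bigr),
\]
where a term $[f;B',E']$ is omitted if $B'\cup E'\notin\cS$. For down-closed families $\partial^2=0$ by the usual cancellation. A convex family is a difference of two nested down-closed families, and its complex is the quotient of theirs. Reordering $V$ only changes signs, and if $\cS\subseteq2^W$ then only $G[W]$ matters.

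We write $H_i(\cS)$ for the homology of this complex. Let $h(G,L;\cS)$, or just $h(\cS)$, be the largest $i$ with $H_i(\cS)\ne0$. A maximum over the empty set is $-\infty$. If $\cK$ is down-closed, then $H_0(\cK)$ is the direct sum of the spaces $\Fun(B)$, $B\in\cK$, with each function identified with its images on larger sets in $\cK$. In particular $H_0(2^V)=\Fun(V)$.

A partition of a convex family $\cS$ into $\cS_1,\dots,\cS_m$ is \emph{ordered} if no member of a later part is a subset of a member of an earlier part. The parts are then convex, and initial segments of the partition give subcomplexes. The long exact sequence in homology yields the following.

\begin{lemma}\label{lem:split}
For an ordered partition, $h(\cS)\le\max_jh(\cS_j)$. If $h(\cS_j)\le0$ for all $j\ge2$, then $H_0(\cS_1)\to H_0(\cS)$ is injective.
\end{lemma}

Our main tool is the removal of a single vertex. Part (c) below corresponds to the cover by stars in~\cite{BLVZ}.

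\begin{lemma}\label{lem:vertex}
Let $v\in V$, let $\cS\subseteq2^{V-v}$ be convex, and put $\cS+v=\{S+v:S\in\cS\}$. For $T\subseteq L(v)$, let $L^T$ be obtained by deleting the colours in $T$ from the lists of all neighbours of $v$, and put $h^T=h(G-v,L^T;\cS)$. Then:
\begin{enumerate}
\item[(a)] $h(G,L;\cS\cup(\cS+v))\le\max_{|T|=1}h^T$.
\item[(b)] $h(G,L;\cS+v)\le\max\{h^\emptyset+1,\ \max_{|T|=1}h^T\}$.
\item[(c)] If $|L(v)|>\deg(v)$, then $h(G,L;\cS+v)\le\max_{|T|\ge2}\,(h^T-|T|+2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $v$ first in the order and let $M^j=\bigoplus_{|T|=j}C(G-v,L^T;\cS)$. For both families in the statement, the summands with $v\in B$ form a subcomplex. Splitting according to the colour of $v$ identifies it with $M^1$. In (a) the quotient is, up to sign, the mapping cone of the identity of $M^0$, which is acyclic. The complex of $\cS+v$ is, up to sign, the mapping cone of the map $M^0\to M^1$ that restricts functions to the smaller sets of colourings. This gives (b).

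For (c), the restriction maps with alternating signs form a sequence of complexes
\[
0\to M^0\to M^1\to M^2\to\cdots\to M^{|L(v)|}\to0 .
\]
As a sequence of vector spaces, it is a direct sum over pairs $(B,E)$ and legal colourings $\sigma$ of $B$. The summand of $\sigma$ is the augmented cochain complex of the simplex on those colours in $L(v)$ that $\sigma$ gives to no neighbour of $v$. There is at least one such colour, so the sequence is exact.

Let $Z^j$ be the kernel of $M^j\to M^{j+1}$. The cone of the injection $M^0\to M^1$ has the same homology as its cokernel $Z^2$. The exact sequences $0\to Z^j\to M^j\to Z^{j+1}\to0$ show that $H_i(Z^j)=0$ whenever $H_i(M^j)=0$ and $H_{i+1}(Z^{j+1})=0$. Hence $H_i(Z^2)=0$ if $H_{i+j-2}(M^j)=0$ for all $j\ge2$.
\end{proof}

Applying (a) to every vertex gives $h(2^V)\le0$. The long exact sequence then gives the following criterion.

\begin{lemma}\label{lem:criterion}
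Let $\cK\subseteq2^V$ be down-closed. If $h(\cK)\le0$ and $H_0(\cK)\to\Fun(V)$ is injective, then $h(2^V\setminus\cK)\le0$.
\end{lemma}

\subsection{From Layers to Degree}

Let $\delta:2^V\to\mathbb R$ be submodular, that is, $\delta(S\cup T)+\delta(S\cap T)\le\delta(S)+\delta(T)$. Any sum of vertex weights minus a positive multiple of $e(S)$ is an example. The \emph{layer} of $W\subseteq V$ is the convex family
\[
\Lay(W,\delta)=\{S\subseteq W:\ \delta(S')\ge\delta(W)\text{ whenever }S\subseteq S'\subseteq W\}.
\]

\begin{lemma}\label{lem:closure}
Let $s\in(0,\infty]$ and $\tau\in\mathbb R$. Suppose that all sets $W$ with $|W|\le s$ and $\delta(W)\le\tau$ have $|W|\le s/2$, and let $\cK$ consist of all subsets of such sets. For $S\in\cK$, consider the minimisers of $\delta$ among the supersets of $S$ of size at most $s$. One of them, denoted $\cl(S)$, contains all the others. Call the sets of the form $\cl(S)$ \emph{closed}. Then:
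\begin{enumerate}
\item[(a)] If $W$ is closed and $S\subseteq W$, then $\cl(S)\subseteq W$, with equality if and only if $S\in\Lay(W,\delta)$.
\item[(b)] If $W$ is closed, $W\subsetneq W'$ and $|W'|\le s$, then $\delta(W)<\delta(W')$.
\item[(c)] The layers of the closed sets $W$, listed by nondecreasing $\delta(W)$, form an ordered partition of $\cK$.
\end{enumerate}
\end{lemma}

\begin{proof}
Minimisers have size at most $s/2$, so by submodularity the union of two of them is again a minimiser. This proves that $\cl(S)$ exists, and (b) follows from its maximality.

For (a), let $W'=\cl(S)$. Since $S\subseteq W\cap W'$, we have $\delta(W\cap W')\ge\delta(W')$, and so $\delta(W\cup W')\le\delta(W)$. By (b), $W'\subseteq W$. If $W'=W$, then $S\in\Lay(W,\delta)$ by definition. Conversely, if $S\in\Lay(W,\delta)$ then $\delta(W')\ge\delta(W)$, so $W$ is a minimiser for $S$ and $W=W'$. Part (c) follows from (a) and (b).
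\end{proof}

Write $\delta_\rho(S)=\rho|S|-e(S)$. We say that $\rho>0$ is \emph{admissible} for $k$ and $\F$ if every graph, with all lists equal to $[k]$, satisfies $h(\Lay(V,\delta_\rho))\le0$.

\begin{proposition}\label{pr:degree}
Let $\rho$ be admissible and $0<\eps<1$. If $G$ is $(s,(1-\eps)\rho)$-sparse, then the $k$-colourability of $G$ has no refutation of degree at most $\eps s/2$.
\end{proposition}

\begin{proof}
Let $D=\lfloor\eps s/2\rfloor$. We may assume that $D\ge1$. For $0\le t\le D$, let $\cK_t$ consist of all subsets of the sets $W$ with $|W|\le s$ and $\delta_\rho(W)\le t\rho$. Sparsity gives $\delta_\rho(W)\ge\eps\rho|W|$, so these sets have size at most $t/\eps\le s/2$. In particular $\cK_0=\{\emptyset\}$. Adding a vertex increases $\delta_\rho$ by at most $\rho$, so $S\in\cK_{t-1}$ implies $S+v\in\cK_t$. Thus $\cK_t$ contains every set of size at most $t$.

Apply Lemma~\ref{lem:closure} with $\tau=D\rho$. Each $\cK_t$ is the union of an initial segment of the resulting partition of $\cK_D$, and every layer has $h\le0$ by admissibility. By Lemma~\ref{lem:split},
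\begin{equation}\label{eq:inj}
H_0(\cK_t)\to H_0(\cK_D)\text{ is injective for every }t\le D .
\end{equation}

By (E1), a monomial of degree at most $t$ defines a function in $\Fun(S)$ for some $S$ with $|S|\le t$, and hence a class in $H_0(\cK_t)$. Extend this to a linear map $\Lambda_t$ on polynomials of degree at most $t$. Taking $t=0$ in~\eqref{eq:inj} shows that $\Lambda_D(1)\ne0$. It therefore suffices to prove that $\Lambda_D$ vanishes on every line of a derivation of degree at most $D$.

For axioms this follows from (E2), and for linear combinations it is clear. Suppose that $xP$ is derived from $P$, where $x$ is a variable of the vertex $v$ and $\Lambda_D(P)=0$. Then $\deg P\le D-1$, so $\Lambda_{D-1}(P)=0$ by~\eqref{eq:inj}. Multiplication by $x$ maps $\Fun(S)$ to $\Fun(S+v)$ and commutes with enlarging $S$. It thus induces a linear map $H_0(\cK_{D-1})\to H_0(\cK_D)$, which takes $\Lambda_{D-1}(P)$ to $\Lambda_D(xP)$. Hence $\Lambda_D(xP)=0$.
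\end{proof}

\subsection{Four or More Colours}

We first consider the family $\{V\}$ with a single member. Up to reindexing, its complex is the augmented cochain complex of the simplicial complex of legal partial colourings.

\begin{lemma}\label{lem:anyfield}
Let $r\ge1$ and let $G$ be an ordered graph. If every vertex satisfies $\deg^+(v)\le r$ and $|L(v)|\ge r+\deg^+(v)+2\deg^-(v)$, then $h(G,L;\{V\})\le0$.
\end{lemma}

\begin{proof}
Keep the assumption on $\deg^+$ but allow arbitrary lists, and put
\[
\psi(v)=\max\{0,\ r+\deg^+(v)+2\deg^-(v)-|L(v)|\},\qquad\Psi=\sum_v\psi(v).
\]
We prove $h(\{V\})\le\Psi/r$ by induction on $|V|$. For $V=\emptyset$ both sides are $0$.

Let $v$ be the first vertex. It has at most $r$ neighbours. On passing to $(G-v,L^T)$, each of them loses one earlier neighbour and at most $|T|$ colours, so its value of $\psi$ grows by at most $\max\{0,|T|-2\}$. By induction,
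\[
h^T\le(\Psi-\psi(v))/r+\max\{0,|T|-2\}.
\]
If $|L(v)|>\deg(v)$, the claim follows from Lemma~\ref{lem:vertex}(c). Otherwise $\psi(v)\ge r$, and it follows from Lemma~\ref{lem:vertex}(b).
\end{proof}

\begin{lemma}\label{lem:charzero}
Let $\F$ have characteristic zero and let $G$ be an ordered graph. If every vertex satisfies $|L(v)|>\frac32\deg^+(v)+3\deg^-(v)$, then $h(G,L;\{V\})\le0$.
\end{lemma}

\begin{proof}
The complex is defined over the integers, so we may take $\F=\mathbb R$. We use induction on $|V|$. The hypothesis passes to induced subgraphs, so by Lemma~\ref{lem:split} the family $\cK$ of proper subsets of $V$ has $h(\cK)\le0$. By Lemma~\ref{lem:criterion}, it remains to show that any $z$ in the kernel of $H_0(\cK)\to\Fun(V)$ is zero.

Put $s_v=|L(v)|-\deg(v)$, so that $s_v>\frac12\deg^+(v)+2\deg^-(v)\ge0$. Every legal partial colouring extends greedily to $V$. We may therefore regard each $\Fun(B)$ as a subspace of $\Fun(V)$, which we give the standard inner product. Represent $z$ by functions $f_v\in\Fun(V-v)$, $v\in V$, with $\sum_v\|f_v\|^2$ as small as possible. Then $\sum_vf_v=0$.

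Let $u\ne v$. Moving an element of $\Fun(V-u-v)$ from $f_u$ to $f_v$ does not change $z$. By minimality, $f_u$ and $f_v$ have the same orthogonal projection $g$ onto $\Fun(V-u-v)$. Hence
\[
\langle f_u,f_v\rangle=\|g\|^2+\langle f_u-g,f_v-g\rangle .
\]
Fix a legal colouring of $V-u-v$, and let $P$ and $Q$ be the sets of colours still available at $u$ and at $v$. On the legal extensions $(a,b)\in P\times Q$, the function $f_v-g$ has the form $\varphi(a)$ and $f_u-g$ has the form $\xi(b)$. Both sum to zero over these extensions. If $u$ and $v$ are not adjacent, then all pairs are legal and the sum of $\varphi(a)\xi(b)$ is zero. So $\langle f_u,f_v\rangle\ge0$ in this case.

If $u$ and $v$ are adjacent, then the legal pairs are those with $a\ne b$, and $|P|-1\ge s_u$ and $|Q|-1\ge s_v$. Let $\varphi'$ be $\varphi$ minus its average over $P$. Then
\[
\sum_{a\ne b}\varphi(a)\xi(b)=\sum_{a\ne b}\varphi'(a)\xi(b)=-\sum_{a\in P\cap Q}\varphi'(a)\xi(a).
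\]
By Cauchy--Schwarz, the square of this quantity is at most
\[
\sum_{a\in P}\varphi(a)^2\sum_{b\in Q}\xi(b)^2\le\frac1{s_us_v}\sum_{a\ne b}\varphi(a)^2\sum_{a\ne b}\xi(b)^2 .
\]
Put $w_v=\|f_v\|/\sqrt{s_v}$. Summing over the colourings of $V-u-v$, and using Cauchy--Schwarz and $\|f_v-g\|\le\|f_v\|$, we obtain $\langle f_u,f_v\rangle\ge-w_uw_v$.

For each edge with $u<v$ we now use $2w_uw_v\le\frac12w_u^2+2w_v^2$. This gives
\[
0=\Bigl\|\sum_vf_v\Bigr\|^2\ge\sum_v\Bigl(s_v-\tfrac12\deg^+(v)-2\deg^-(v)\Bigr)w_v^2 .
\]
All coefficients are positive. So every $f_v$ is zero, and $z=0$.
\end{proof}

A layer may involve vertices of arbitrarily large degree. The next proof shows that the two lemmas suffice nevertheless.

\begin{proposition}\label{pr:many}
For $k\ge4$, the number $\rho_k$ is admissible.
\end{proposition}

\begin{proof}
Let $r=2\rho_k-1$. This is an integer, with $k\ge2r$ in positive characteristic and $k>\frac32r$ in characteristic zero. Write $\delta=\delta_{\rho_k}$ and $\cS=\Lay(V,\delta)$. For $A\subseteq Y\subseteq V$ let $[A,Y]=\{S:A\subseteq S\subseteq Y\}$. Call this interval \emph{light} if $A$ can be ordered so that
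\begin{equation}\label{eq:light}
\deg_Y(v)+\deg^-(v)\le r\qquad\text{for all }v\in A .
\end{equation}
Here and below, $\deg^-$ and $\deg^+$ refer to $G[A]$.

We first show that a light interval has $h\le0$. Applying Lemma~\ref{lem:vertex}(a) to all vertices of $Y\setminus A$ reduces this to showing $h(G[A],L;\{A\})\le0$ for lists with $|L(v)|\ge k-\deg_{Y\setminus A}(v)$. Condition~\eqref{eq:light} says that
\[
\deg_{Y\setminus A}(v)+\deg^+(v)+2\deg^-(v)\le r .
\]
If $k\ge2r$, then Lemma~\ref{lem:anyfield} applies. In characteristic zero we have $|L(v)|>\frac32(r-\deg_{Y\setminus A}(v))$, and Lemma~\ref{lem:charzero} applies.

Next we prove $h(\cS\cap[A,Y])\le0$ for all light intervals, by induction on $|Y\setminus A|$. The proposition is the case $[\emptyset,V]$. The family $\cS$ is up-closed. So the intersection is empty if $Y\notin\cS$, and it is the whole interval if $A\in\cS$.

Suppose then that $Y\in\cS$ and $A\notin\cS$. There is a set $W\supseteq A$ with $\delta(W)<\delta(V)$, and by submodularity
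\[
\delta(Y)-\delta(Y\cap W)\ge\delta(Y\cup W)-\delta(W)\ge\delta(V)-\delta(W)>0 .
\]
With $X=Y\setminus W$, this means that
\[
\sum_{v\in X}\bigl(\deg_Y(v)+\deg_{Y\cap W}(v)\bigr)=2\bigl(e(Y)-e(Y\cap W)\bigr)<(r+1)|X| .
\]
Since $A\subseteq Y\cap W$, some $v\in X$ has $\deg_Y(v)+\deg_A(v)\le r$. The interval $[A,Y-v]$ is light, and so is $[A+v,Y]$ with $v$ placed last. These two intervals form an ordered partition of $[A,Y]$, so Lemma~\ref{lem:split} completes the induction.
\end{proof}

\subsection{Three Colours}

The following lemma will colour the complement of a closed set. Its roots will be the neighbours of that set, and each of them is to see only one colour.

\begin{lemma}\label{lem:roots}
Consider a graph on a set $X$ whose vertices are divided into \emph{plain vertices}, of weight $4$, and \emph{roots} and \emph{pins}, of weight $1$. Each pin has a prescribed colour. Let $\phi(Z)$ be the weight of $Z$ minus $3e(Z)$, and assume that $\phi(Z)>0$ for all nonempty $Z\subseteq X$. Then no two vertices of weight $1$ are adjacent. Moreover, there is a map $\chi:X\to[3]$ that gives the pins their prescribed colours and whose monochromatic edges are exactly the edges containing a root.
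\end{lemma}

\begin{proof}
Two adjacent vertices of weight $1$ would have $\phi=-1$. Call an edge a \emph{link} if it contains a root, and call the components of the graph of links \emph{classes}. Every link joins a root to a plain vertex, and each pin is a class by itself. The \emph{value} of a subgraph is its weight minus three times its number of edges. By assumption, every nonempty subgraph has positive value.

Take $t\ge2$ plain vertices in one class and a minimal tree of links containing them. Say the tree has $a$ plain vertices and $m\ge1$ roots. All its leaves are among the $t$ given vertices, so counting edges at their plain ends gives $a+m-1\ge2a-t$. The value of the tree is therefore
\begin{equation}\label{eq:tree}
4a+m-3(a+m-1)=a-2m+3\le t+2-m\le t+1 .
\end{equation}
The case $t=2$ shows that every edge inside a class is a link, since otherwise we would get a subgraph of value at most $0$. Contracting the classes thus gives a loopless multigraph, and we need a legal $3$-colouring of it that respects the pins.

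Repeatedly delete from this multigraph a vertex of degree at most $2$ that is not a pin. If only pins remain, we colour greedily in reverse order. Otherwise, after discarding isolated pins, we are left with a nonempty multigraph in which pins have degree at least $1$ and all other vertices have degree at least $3$.

In each remaining class, of degree $j$ say, take a minimal tree of links containing the ends of its $j$ edges. Its value is $1$ for a pin, and at most $\max\{4,j+1\}$ otherwise by~\eqref{eq:tree}. In both cases it is at most $3j/2$. These trees and the remaining edges form a subgraph of value at most $\sum3j/2-3\sum j/2=0$, which is a contradiction.
\end{proof}

\begin{proposition}\label{pr:three}
Let $G$ be a graph on $V$, let $b:V\to\{0,1,2,\dots\}$, and let the lists $L(v)\subseteq[3]$ satisfy $|L(v)|\ge3-2b(v)$. Put
\[
\delta(S)=\sum_{v\in S}(4-3b(v))-3e(S).
\]
Then $h(G,L;\Lay(V,\delta))\le0$. In particular, taking $b=0$, the number $\rho_3=4/3$ is admissible for $k=3$.
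\end{proposition}

\begin{proof}
We use induction on $|V|$. Apply Lemma~\ref{lem:closure} with $s=\infty$ and $\tau=\delta(V)-1$. As $\delta$ is integer-valued, we get $\cK=2^V\setminus\Lay(V,\delta)$. List the closed sets as $W_1,W_2,\dots$ by nondecreasing $\delta$. They are proper subsets of $V$, so $h(\cK)\le0$ by induction. By Lemma~\ref{lem:criterion}, it remains to show that $H_0(\cK)\to\Fun(V)$ is injective.

Suppose that $z\ne0$ lies in the kernel. Represent it as $f_1+\dots+f_i$ with $f_j\in\Fun(W_j)$ and $i$ as small as possible, and let $W=W_i$. We will prove that
\begin{equation}\label{eq:goal}
\text{the class of $f_i$ in $H_0(\Lay(W,\delta))$ is zero.}
\end{equation}
This says that $f_i$ is a sum of functions on sets $S\subseteq W$ outside $\Lay(W,\delta)$. By Lemma~\ref{lem:closure}, the closures of these sets come before $W$ in the list. So~\eqref{eq:goal} contradicts the choice of $i$.

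\emph{Colouring the complement of $W$.} Let $X=V\setminus W$, and for $Z\subseteq X$ put
\[
\phi(Z)=\delta(W\cup Z)-\delta(W)=\sum_{x\in Z}\bigl(4-3b(x)-3\deg_W(x)\bigr)-3e(Z).
\]
Since $W$ is closed, $\phi(Z)>0$ for $Z\ne\emptyset$. Hence for each $x\in X$ the pair $(b(x),\deg_W(x))$ is $(0,0)$, $(0,1)$ or $(1,0)$. Call $x$ plain, a root or a pin, respectively. Plain vertices and roots have the list $[3]$. A pin has a nonempty list, and we prescribe any colour from it. Let $\chi$ be given by Lemma~\ref{lem:roots}.

Let $R$ be the set of roots. In the graph $G^*=G[W\cup R]$, each root has degree $1$. Give each root $x$ the list $[3]\setminus\{\chi(x)\}$, and keep the lists on $W$. Any legal partial colouring of $G^*$, combined with $\chi$ on $X\setminus R$, is legal in $G$. Substituting $\chi$ on $X\setminus R$ into the identity $f_1+\dots+f_i=0$ therefore gives
\begin{equation}\label{eq:relation}
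f_i=-\sum_{j<i}f_j^*
\end{equation}
on the legal colourings of $G^*$, where $f_j^*\in\Fun(W_j\cap(W\cup R))$. From now on we work in $G^*$ with these lists.

\emph{Removing the other terms.} For $J\subseteq R$, let $\delta_J$ be the function on $2^W$ obtained from $\delta$ by replacing $b(w)$ with $b_J(w)=b(w)+\deg_J(w)$. For $S\subseteq W$ we have
\begin{equation}\label{eq:deltaJ}
\delta_J(S)-\delta_J(W)=\delta(S)-\delta(W)+3e(J,W\setminus S).
\end{equation}
Put $\cS_J=\{S\cup J:S\in\Lay(W,\delta_J)\}$ and $\cS^*=\bigcup_{J\subseteq R}\cS_J$. By~\eqref{eq:deltaJ}, the family $\Lay(W,\delta_J)$ grows with $J$, so $\cS^*$ is up-closed in $2^{W\cup R}$.

Fix $j<i$, and let $S=W_j\cap W$, $Z=W_j\setminus W$ and $J=Z\cap R$. In $X$ only roots have neighbours in $W$, so $\delta(W_j)=\delta(S)+\phi(Z)+3e(J,W\setminus S)$. Together with~\eqref{eq:deltaJ} this gives
\[
\delta_J(S)-\delta_J(W)=\delta(W_j)-\delta(W)-\phi(Z).
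\]
The right-hand side is negative. Indeed, if $Z\ne\emptyset$ then $\phi(Z)>0$ and $\delta(W_j)\le\delta(W)$, while if $Z=\emptyset$ then $\delta(W_j)<\delta(W)$ by Lemma~\ref{lem:closure}(b). Thus $S\cup J\notin\cS^*$, and the quotient map $\Fun(W\cup R)\to H_0(\cS^*)$ sends $f_j^*$ to zero. By~\eqref{eq:relation}, the class of $f_i$ in $H_0(\cS^*)$ is zero.

\emph{Removing the roots.} The families $\cS_J$, listed by increasing $|J|$, form an ordered partition of $\cS^*$ whose first part is $\Lay(W,\delta)$. Each root has two colours and one neighbour. Applying Lemma~\ref{lem:vertex}(c) to the roots in $J$ one at a time gives
\[
h(\cS_J)\le h\bigl(G[W],L_J;\Lay(W,\delta_J)\bigr),
\]
where $L_J(w)$ is $L(w)$ with at most $2\deg_J(w)$ colours deleted. Then $|L_J(w)|\ge3-2b_J(w)$, so $h(\cS_J)\le0$ by the induction hypothesis. By Lemma~\ref{lem:split}, the map $H_0(\Lay(W,\delta))\to H_0(\cS^*)$ is injective. This proves~\eqref{eq:goal}.
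\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{th:sparse}]
By Propositions~\ref{pr:many} and~\ref{pr:three}, $\rho_k$ is admissible for every $k\ge3$. Now apply Proposition~\ref{pr:degree}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:random}]
Write $\rho=\rho_k$ and $x=d/k\ge1$, and put
\[
\eps=\frac{k}{8(k+\ln x)},\qquad\alpha=(1-\eps)\rho,\qquad
s=n\,(2e)^{-1/(\alpha-1)}\Bigl(\frac{ed}{2\alpha}\Bigr)^{-\alpha/(\alpha-1)} .
\]
We have $\rho\ge\max\{4/3,k/4\}$ and $\eps\le1/8$. Hence $\alpha\ge7/6$, $\alpha-1\ge\rho/8$, $\rho-1\ge\rho/4$ and $ed/(2\alpha)\le7x$. It follows that
\[
\frac{\alpha}{\alpha-1}-\gamma_k=\frac{\eps\rho}{(\alpha-1)(\rho-1)}\le\frac{128\eps}{k}=\frac{16}{k+\ln x}.
\]
Therefore $s\ge(2e)^{-6}\,7^{-7}e^{-16}\,n\,x^{-\gamma_k}$. In particular $\eps s/2\ge c\beta$ for an absolute constant $c>0$, and $s\to\infty$.

A binomial random variable with mean at most $\mu$ is at least $a$ with probability at most $(e\mu/a)^a$. So the probability that $G$ is not $(s,\alpha)$-sparse is at most
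\[
\sum_{1\le j\le s}\Bigl(\frac{en}{j}\Bigr)^j\Bigl(\frac{ejd}{2\alpha n}\Bigr)^{\alpha j}
=\sum_{1\le j\le s}\Bigl(\frac12\Bigl(\frac js\Bigr)^{\alpha-1}\Bigr)^j
\le\sum_{j\ge1}2^{-j}\Bigl(\frac js\Bigr)^{1/6}=o(1).
\]
The result now follows from Theorem~\ref{th:sparse}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Take $d=n^{1/4-\eps/2}$ in (a) and $d=n^{1-\eps/2}$ in (b). By a union bound, a.a.s.\ $\cG(n,d/n)$ has no independent set of size $\lceil3n\ln n/d\rceil$, so its chromatic number is $\Omega(d/\log n)$. In (a), Theorem~\ref{th:random} gives degree $\Omega(n^{2\eps}/\log n)$. In (b) we have $\gamma_k\le1+\eps/4$, and it gives degree $\Omega(n^{\eps/4+\eps^2/8}/\log n)$.
\end{proof}

\section{Low-Degree Refutations for Random Graphs}\label{sec:upper}

We describe the refutations as strategies. A prover asks an adversary for the colours of vertices, may forget answers, and wins on holding both ends of a monochromatic edge. A winning strategy that never holds more than $D$ vertices gives a refutation of degree $D$ in the Boolean encoding.

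To see this, represent a position $\sigma$ by the monomial $x_\sigma=\prod_vx_{v,\sigma(v)}$, and derive these monomials backwards from the end of the game. A final position is a multiple of an axiom, and forgetting corresponds to multiplication. For a question about $v$, we obtain $x_\sigma$ from the monomials $x_\sigma x_{v,c}$ and the polynomial $x_\sigma(\sum_cx_{v,c}-1)$. The initial position is the monomial $1$.

Write $p=d/n$. Any assignment of $q$ colours to $m\ge2q$ vertices has at least $m^2/(4q)$ monochromatic pairs. So for a fixed set of $m\ge2q$ vertices in $\cG(n,p)$,
\begin{equation}\label{eq:first}
\Pr[\text{the set induces a $q$-colourable graph}]\le q^m\exp\bigl(-pm^2/(4q)\bigr).
\end{equation}
The next strategy eliminates colours until only two are left. It is in the spirit of the backtracking upper bounds in~\cite{BCMM}.

\begin{lemma}\label{lem:strategy}
Let $t$ and $m$ be positive integers with
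\[
\max\{16/p,\ 10k^2t\}\le m\le\frac n{2k}\bigl(1-e^{-tp}\bigr)^{k-2}.
\]
With probability at least $1-e^{-m/8}$, the $k$-colourability of $\cG(n,p)$ has a refutation of degree at most $2kt$.
\end{lemma}

\begin{proof}
The hypothesis implies $n\ge k^2$, so we can split the vertices into parts $V_1,\dots,V_{k-1}$ of size at least $n/k$. The prover builds sets $S_i\subseteq V_i$ of size $t$, for $i\le k-2$, that are monochromatic in distinct colours. Let $B_i$ be the set of vertices in $V_i$ that have a neighbour in each of $S_1,\dots,S_{i-1}$.

In round $i\le k-2$, the prover asks about the first $kt$ vertices of $B_i$. Unless this wins the game, $t$ of them receive the same new colour. They form $S_i$, and the others are forgotten. After the last round, only two colours remain for the vertices of $B_{k-1}$. If this set contains an odd cycle, the prover wins by walking around it while holding three of its vertices. At most $2kt$ vertices are held at any time.

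The sets $S_i$ are determined by their positions among the vertices asked about, and there are at most $2^{k(k-2)t}$ sequences of positions. Fix one sequence and expose the edges part by part. The vertices of $V_i$ belong to $B_i$ independently, each with probability at least $(1-e^{-tp})^{k-2}$. By the Chernoff bound, $|B_i|<m$ with probability at most $e^{-m/4}$. By~\eqref{eq:first}, the first $m$ vertices of $B_{k-1}$ induce a bipartite graph with probability at most $2^me^{-2m}\le e^{-m}$. The total failure probability is thus at most $k\,2^{k(k-2)t}e^{-m/4}\le e^{-m/8}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:upper}]
In (a), the graph a.a.s.\ contains a clique on $k+1$ vertices~\cite{ER}, and the prover asks about all of them. In (b), the prover asks about the first $m=\lceil8k\ln k/p\rceil$ vertices. By~\eqref{eq:first}, they induce a $k$-colourable graph with probability at most $k^{-m}=o(1)$.

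For (c), let $\theta=68k\,d^{-1/(k-2)}$, $t=\lceil\theta/p\rceil$ and $m=\lceil16/p\rceil$. For large $d$ we have $\theta\le1$, so
\[
\frac n{2k}\bigl(1-e^{-tp}\bigr)^{k-2}\ge\frac n{2k}(\theta/2)^{k-2}\ge17/p\ge m .
\]
Also $10k^2tp\le10k^2(\theta+p)\le16$ when $d$ is large and $p$ is small. Lemma~\ref{lem:strategy} applies, with $m\to\infty$.

For (d), let $t=\lceil\ln(4K)/p\rceil$ and $m=\lfloor n/(2k\sqrt d)\rfloor$. Then $(1-e^{-tp})^k\ge e^{-k/(2K)}\ge d^{-1/2}$. Moreover $mp=\Omega_K(\sqrt d/\ln d)$, whereas $k^2tp=O_K(\ln^2d)$. So Lemma~\ref{lem:strategy} applies for large $d$, again with $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
We have $\gamma_k-1\le10/k$ for all $k\ge3$. For $k\ge\ln d$ this gives $\beta\ge\frac12e^{-10}nk/d$, and also $nk/d\ge\ln n$. The lower bound thus follows from Theorem~\ref{th:random}. The upper bounds are parts (b) and (d) of Proposition~\ref{pr:upper}, where (b) also covers the case $k=O(\log d)$ with $d$ bounded.
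\end{proof}

\section{Concluding Remarks}\label{sec:concl}

We have shown that sparsity of small subgraphs is by itself enough to make colouring hard for polynomial calculus, and that the permitted density is linear in the number of colours. Disjoint copies of the clique on $k+1$ vertices show that $\rho_k$ in Theorem~\ref{th:sparse} cannot be replaced by anything larger than $k/2$. Our values are within a factor $2$ of this, and within a factor $9/8$ for three colours.

\begin{openproblem}
Is $k/2$ admissible for every $k\ge3$ and every field?
\end{openproblem}

A positive answer would give the exponent $k/(k-2)$ in Theorem~\ref{th:random}. For constant $d$, where cliques play no role, the true exponent could be as small as the value $1+1/(k-2)$ in Proposition~\ref{pr:upper}(c). At the other end of the range, when $k$ is much larger than $\log d$, a factor of up to $\log k$ separates our bounds.

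\begin{openproblem}
For $k=\lfloor\sqrt n\rfloor$, does polynomial calculus need degree $\Omega(k\log k)$ to refute that $\cG(n,1/2)$ is $k$-colourable?
\end{openproblem}

Finally, the graphs in Corollary~\ref{cor:gap} are random, whereas those of~\cite{LN} are explicit.

\begin{openproblem}
Construct explicit graphs of chromatic number $n^{1-\eps}$ for which refuting $k$-colourability, for some constant $k$, requires degree $n^{\Omega(1)}$.
\end{openproblem}

\end{document}
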